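\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\title{The Muskat problem with $\dot B^1_{\infty,\infty}$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-phase Muskat equation with equal viscosities, in the stable regime and in every dimension. For bounded initial data that are small in $\dot B^1_{\infty,\infty}$ we prove global existence, uniqueness, stability and instantaneous smoothing. For arbitrary bounded data in the closure of $C^2$ in $\dot B^1_{\infty,\infty}$ we prove the same locally in time. For the 2D problem the $\dot B^1_{\infty,\infty}$ and $BMO^1$ norms are propagated. This answers the question of well-posedness in $BMO^1$ raised by Chen and Nguyen. The results hold in a larger class, defined by a scale invariant flatness condition. It contains nowhere differentiable interfaces of infinite length, and interfaces that are only H\"older continuous.
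\end{abstract}

\section{Introduction and main results}

The Muskat problem describes two immiscible incompressible fluids in a porous medium. Each fluid obeys Darcy's law, the pressure and the normal velocity are continuous across the interface, and the interface moves with the flow. We consider equal viscosities, with the heavier fluid below a graph $y=f(t,x)$, $x\in\R^d$. The cases $d=1$ and $d=2$ are the 2D and 3D problems. In suitable units $f$ solves the contour equation \cite{CG}
\begin{equation}\label{muskat}
\partial_tf(x)=c_d\int_{\R^d}\frac{\alpha\cdot\nabla_x\delta_\alpha f(x)}{(|\alpha|^2+(\delta_\alpha f(x))^2)^{\frac{d+1}2}}\,d\alpha,\qquad \delta_\alpha f(x)=f(x+\alpha)-f(x).
\end{equation}
The constant $c_d$ is chosen so that the linearization at zero is $\partial_t+\Lambda$, where $\Lambda=(-\Delta)^{1/2}$. The equation is invariant under $f\mapsto r^{-1}f(rt,rx)$. The spaces $\dot W^{1,\infty}$, $\dot H^{1+d/2}$ and $BMO^1=\{\nabla f\in BMO\}$ are critical for this scaling, and all of them embed in the Zygmund class $\dot B^1_{\infty,\infty}$.

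Local well-posedness in subcritical spaces is due to C\'ordoba and Gancedo \cite{CG}, Matioc \cite{Ma}, and H.~Q.~Nguyen and Pausader \cite{NP}, among others. Large smooth graphs can overturn \cite{CCFGL}, so a global theorem needs a restriction on the data. Global solutions are known under a bound on the Wiener norm \cite{CCGS}, on the slope \cite{Cam1,Cam2}, or on the $\dot B^1_{\infty,1}$ norm \cite{Ng}, and for Lipschitz data with small $\dot H^{1+d/2}$ norm \cite{CL,GL,AN3}. Chen, Q.-H.~Nguyen and Xu \cite{CNX} treated $C^1$ data, and small corners were studied in \cite{GGHP}. All these results concern bounded slopes. For $d=1$, Alazard and Q.-H.~Nguyen \cite{AN1,AN2} removed this assumption and reached the endpoint space $H^{3/2}$. For $d=2$, the critical results known to us require a bounded slope.

The Peskin problem has the same scaling. Chen and Q.-H.~Nguyen \cite{CN} solved it for small data in $\dot B^1_{\infty,\infty}$ and for data in the closure of $C^2$ in that space; see \cite{CHN} for later work on related equations. They pointed out that for the Muskat equation the corresponding problem was open even in $BMO^1$. The difficulty is that the principal part of the Peskin equation is linear, whereas that of \eqref{muskat} is, for $d=1$, the degenerate operator $(1+f_x^2)^{-1}\Lambda$. For data in $BMO^1$ the slope can be unbounded on every interval. In this paper we solve this problem.

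To explain the main idea, let $\jp a=(1+|a|^2)^{1/2}$ and
$$|\alpha|_a=(|\alpha|^2+(a\cdot\alpha)^2)^{1/2},$$
the length of $\alpha$ measured on a plane of slope $a$. The linearization of \eqref{muskat} at this plane is
$$\partial_tw+\jp a^{-1}(-\Delta_a)^{1/2}w=0,$$
where $\Delta_a$ is the Laplacian of the metric $|\cdot|_a$. Thus the ellipsoid $\{|\alpha|_a\le\ell\}$ is smoothed in time $\ell\jp a$. We do not work in a fixed function space. We attach such an ellipsoid and such a time to every point and every scale of the solution. In the corresponding variables the equation is a perturbation of $\partial_t+\Lambda$, uniformly in $a$. Moreover, the metric changes only by a factor close to one from each scale to the next. The degeneracy therefore costs only small powers of the ratio of two scales, and the decay of the Poisson kernel absorbs them.

Our flatness condition is a version of Reifenberg's \cite{Re} in which distances to planes are measured vertically. Comparison with a linear solution at every scale goes back to Caffarelli \cite{Ca}. Freezing the coefficients at the local slope is used for Lipschitz or Sobolev solutions in \cite{AN2,CNX}. The sign of the linearized kernel, which we use for uniqueness, is central in \cite{Cam1}.

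The rest of this section contains the formulation and the main results. Section 2 describes the geometry of flat graphs. Section 3 solves the equation in H\"older spaces. The main estimates are in Section 4, and the theorems are proved in Section 5. Two approximation lemmas are left to the Appendix.

\subsection{Formulation}

Let $R_\alpha f(x)=\delta_\alpha f(x)-\alpha\cdot\nabla f(x)$. Then \eqref{muskat} is equivalent to
\begin{equation}\label{eq}
\partial_tf=\N(f):=c_d\int\frac{R_\alpha f}{(|\alpha|^2+(\delta_\alpha f)^2)^{\frac{d+1}2}}\,d\alpha .
\end{equation}
Indeed, the two integrands differ by $|\alpha|^{-d}\alpha\cdot\nabla_\alpha\Phi(\delta_\alpha f/|\alpha|)$ with $\Phi$ odd, and this integrates to zero in polar coordinates. Integrals are principal values at $0$ and $\infty$ when necessary. The spaces $C^k$ and $C^{k,\beta}$ consist of bounded functions on $\R^d$ and carry the inhomogeneous norms. A \emph{classical solution} is $C^1$ in $t$, is bounded in $C^{1,\beta}$ on compact time intervals for some $\beta>0$, and satisfies \eqref{eq} pointwise.

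Let $g$ be continuous. We call $a\in\R^d$ an \emph{$\eta$-slope of $g$ at $(x,\ell)$} if
\begin{equation}\label{slope}
|g(x+\alpha)-g(x)-a\cdot\alpha|\le\eta\ell\qquad\text{whenever }|\alpha|_a\le\ell .
\end{equation}
Given $\ell_0\in(0,\infty]$, we call $g$ \emph{$\eps$-flat up to scale $\ell_0$} if it has an $\eps$-slope at every $(x,\ell)$ with $\ell\le\ell_0$. No bound on the slopes is required. We fix
$$\gamma=\frac1{16},\qquad \sigma=\frac{\gamma}{8(d+2)} .$$
For $N>0$, $t\ge0$ and $\lambda\in\{0,1\}$, we write $g\in\F_\lambda(N,t)$ if at every $(x,\ell)$ with $\ell\le\ell_0$ there is an $\eta$-slope $a$ with
\begin{equation}\label{class}
\eta=N\jp a^{-\lambda}\min\Big\{1,\Big(\frac{\ell\jp a}{t}\Big)^\gamma\Big\}.
\end{equation}
The minimum is $1$ when $t=0$, so $\F_0(\eps,0)$ is the class of $\eps$-flat functions. We suppress $\ell_0$ in this notation. The value $\lambda=1$ is used only to propagate norms when $d=1$. Constants in $\lesssim$ depend only on $d$, unless a subscript or the text says otherwise.

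\subsection{Main results}

\begin{theorem}[Local existence]\label{local}
There are $\eps_0,C_0>0$, depending only on $d$, with the following property. Let $f_0$ be bounded, uniformly continuous and $\eps$-flat up to a scale $\ell_0<\infty$, where $0<\eps\le\eps_0$. Then there are $T>0$ and $f\in C([0,T];L^\infty)$ with $f(0)=f_0$ such that:

\textbf{1)} $f$ is a classical solution on $(0,T]$, and all its derivatives are bounded on $[s,T]\times\R^d$ for each $s>0$;

\textbf{2)} $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ and $f(t)\in\F_0(C_0\eps,t)$ for $0\le t\le T$.

\noindent The time $T$ depends only on $d,\eps,\ell_0,\|f_0\|_{L^\infty}$ and the modulus of continuity of $f_0$.
\end{theorem}

\begin{theorem}[Global existence]\label{global}
If $\ell_0=\infty$, the conclusions of Theorem \ref{local} hold for every $T<\infty$, and $\|\nabla f(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{theorem}

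\begin{proposition}[Uniqueness and stability]\label{unique}
Let $f,g\in C([0,T];L^\infty)$ be classical solutions on $(0,T]$ with $f(0)=g(0)$. Suppose that each of them is $C_0\eps_0$-flat, up to a fixed positive scale, along some sequence of times tending to $0$. Then $f=g$. Moreover, the solutions in Theorems \ref{local} and \ref{global} satisfy
\begin{equation}\label{stab}
\sup_{0\le t\le T}\|f(t)-g(t)\|_{L^\infty}\le C\|f_0-g_0\|_{L^\infty}^{1/2},
\end{equation}
where $C$ depends on $T$ and on the quantities listed in Theorem \ref{local} for the two data.
\end{proposition}

For a bounded continuous function $g$ put
$$[g]_r=\sup_{x,\ 0<|h|\le r}\frac{|g(x+h)+g(x-h)-2g(x)|}{|h|}.$$
Recall that $[g]_\infty\sim\|g\|_{\dot B^1_{\infty,\infty}}\lesssim\|\nabla g\|_{BMO}$.

\begin{corollary}\label{cor}
There is $\eps_*=\eps_*(d)>0$ such that the following holds for bounded continuous $f_0$.

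\textbf{1)} If $[f_0]_\infty\le\eps_*$, then Theorem \ref{global} applies.

\textbf{2)} If $[f_0]_r\le\eps_*$ for some $r>0$, then Theorem \ref{local} applies. This covers every $f_0$ in the closure of $C^2$ in $\dot B^1_{\infty,\infty}$, of any size.

\textbf{3)} Let $d=1$. In case 1), $\sup_t[f(t)]_\infty\lesssim[f_0]_\infty$. In case 2), $f\in L^\infty(0,T;\dot B^1_{\infty,\infty})$. In both cases, if $f_0'\in BMO$, then
$$\sup_t\|\partial_xf(t)\|_{BMO}\lesssim\|f_0'\|_{BMO}.$$
\end{corollary}

In particular, small bounded data in $BMO^1$ or $\dot H^{1+d/2}$ give global solutions in every dimension, and arbitrary bounded data with gradient in $VMO$ give local ones. The corollary also applies to $\eps\sum_{j\ge0}2^{-j}\cos(2^jx)$, which is nowhere differentiable and whose graph has infinite length over every interval.

The theorems go beyond $\dot B^1_{\infty,\infty}$. For $g(x)=\operatorname{sgn}(x)|x|^{1-\eps}$ and $a=(|x|+r)^{-\eps}$ one has $\int_{x-r}^{x+r}|g'-a|\lesssim\eps ar$. Choosing $r$ with $r\jp a=\ell$ shows that $g$ is $C\eps$-flat. Hence Theorem \ref{local} applies to a smooth truncation of $g$, which is not H\"older continuous of any order above $1-\eps$.

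For comparison, the Navier--Stokes equations are well posed for small data in $BMO^{-1}$ \cite{KT} but ill posed in $\dot B^{-1}_{\infty,\infty}$ \cite{BP}. Like the Peskin equation, the Muskat equation can be solved in the Besov endpoint. Our smallness constants are not explicit, so we do not recover the medium-size thresholds of \cite{CCGS,Cam1,Cam2}. For $d\ge2$ we propagate flatness, and make no claim about propagation of the Besov or $BMO$ norm.

\section{Preliminaries}

Let $Q(a,a')$ be the least $Q$ such that $Q^{-1}|\alpha|_a\le|\alpha|_{a'}\le Q|\alpha|_a$ for all $\alpha$. Since $\jp a=\max_{|\alpha|=1}|\alpha|_a$, the ratio $\jp{a'}/\jp a$ lies in $[Q^{-1},Q]$.

\begin{lemma}\label{compare}
Let $\eta\le1/32$.

\textbf{1)} Let $a,a'$ be $\eta$-slopes of $g$ at $(x,\ell)$ and $(x',\ell')$, with $|x'-x|_a\le\ell/2$ and $\ell/2\le\ell'\le2\ell$. Then
$$|(a-a')\cdot\alpha|\le11\eta\min\{|\alpha|_a,|\alpha|_{a'}\},\qquad Q(a,a')\le1+11\eta\le\tfrac32 .$$

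\textbf{2)} If $|\delta_\alpha g|\le\ell/4$ for $|\alpha|\le r$, every $\eta$-slope $a$ at scale $\ell$ satisfies $\jp a\le\max\{2,\ell/r\}$.
\end{lemma}

\begin{proof}
1) If $\max\{|\alpha|_a,|\alpha|_{a'}\}=\ell/2$, both $a\cdot\alpha$ and $a'\cdot\alpha$ are within $2\eta\ell$ of $\delta_\alpha g(x')$. By homogeneity, $|(a-a')\cdot\alpha|\le8\eta\max\{|\alpha|_a,|\alpha|_{a'}\}$ for all $\alpha$. Now use $||\alpha|_a-|\alpha|_{a'}|\le|(a-a')\cdot\alpha|$.

2) If $\jp a>2$, take $\alpha$ in the direction of $a$ with $|\alpha|_a=\ell$. Then $a\cdot\alpha>\ell/2$, so $|\delta_\alpha g(x)|>\ell/4$. Therefore $\ell/\jp a=|\alpha|>r$.
\end{proof}

By part 2), for $N\le1/32$ the condition $g\in\F_\lambda(N,t)$ passes to locally uniform limits of functions with a common modulus of continuity, and to limits in $t$.

A \emph{frame} is a triple $(x,\ell,a)$. Put $B=(I+a\otimes a)^{-1/2}$ and $b=Ba$. Then $\det B=\jp a^{-1}$ and $|Bz|_a^2=|Bz|^2+(b\cdot z)^2=|z|^2$. In this frame we represent $g$ by
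\begin{equation}\label{frame}
F(z)=\frac{g(x+\ell Bz)-g(x)}\ell-b\cdot z .
\end{equation}
Thus $a$ is a $\nu$-slope at $(x,\ell)$ exactly when $|F|\le\nu$ on the unit ball. The distance between two points of the graph, divided by $\ell$, is
$$D(z,\alpha)=\big(|B\alpha|^2+(b\cdot\alpha+\delta_\alpha F(z))^2\big)^{1/2}.$$

When $\ell_0<\infty$ we need some information above scale $\ell_0$. We then fix $M\ge2$ and $0<\eps\le N$, and assume
\begin{equation}\label{S}
t\le\ell_0,\qquad |\delta_\alpha g|\le\ell_0/8\quad\text{for }|\alpha|\le\ell_0/M .
\end{equation}
We also put $\ell_1=\frac12\ell_0(\eps/M^2)^{4/\sigma}$. When $\ell_0=\infty$, condition \eqref{S} is void and $\ell_1=\infty$.

\begin{lemma}\label{geom}
There is $N_0=N_0(d)\le1/32$ with the following property. Let $g\in\F_\lambda(N,t)$ with $N\le N_0$, and assume \eqref{S}. Let $a$ be a $\nu$-slope of $g$ at $(x,\ell)$, where $\nu\le1/32$ and $\ell\le\ell_1$. Put
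$$\theta=\frac t{\ell\jp a},\qquad n=N\jp a^{-\lambda}\min\{1,\theta^{-\gamma}\},\qquad m=\nu+N\jp a^{-\lambda}\theta^{-\gamma},$$
and $W(z,\rho)=2+|z|+\rho+\rho^{-1}$. Then:

\textbf{1)} $D(z,\alpha)\gtrsim|\alpha|\,W(z,|\alpha|)^{-2\sigma}$.

\textbf{2)} There is $q\in\R^d$ such that $|F(z)-q\cdot z|\lesssim n\jp z^{3/2}$.

\textbf{3)} If $t>0$ and $g\in C^1$, then
$$|\nabla F(z)|\lesssim m\jp z^{3\gamma},\qquad |R_\alpha F(z)|\lesssim m\jp z^{4\gamma}|\alpha|^{1+\gamma/2}\quad(|\alpha|\le1).$$
\end{lemma}

\begin{proof}
Let $L$ be the largest power of two with $L\ell\le\ell_0$, and $L=\infty$ if $\ell_0=\infty$. Below, $\rho\le L$ denotes a power of two. Let $a_{z,\rho}$ be a slope at $(x+\ell Bz,\rho\ell)$ satisfying \eqref{class}, and let $\eta_{z,\rho}$ be its error. Put
$$Q_{z,\rho}=Q(a,a_{z,\rho}),\qquad q_{z,\rho}=B(a_{z,\rho}-a).$$
Say that $\alpha$ \emph{fits} $(z,\rho)$ if $|B\alpha|_{a_{z,\rho}}\le\rho$. In that case
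\begin{equation}\label{fit}
|\delta_\alpha F(z)-q_{z,\rho}\cdot\alpha|\le\eta_{z,\rho}\,\rho .
\end{equation}
If $L<\infty$, then $M^2/\eps\le L^{\sigma/4}$, and $\jp{a_{z,L}}\le M$ by \eqref{S} and Lemma \ref{compare}.

\textbf{Step 1: chains of slopes.} Let $\bar\rho$ be the least power of two above $16(2+|z|+\rho)^2$, or $L$ if that is smaller. Consider the chain
\begin{equation}\label{chain}
a,\ a_{0,1},\ a_{0,2},\ \dots,\ a_{0,\bar\rho},\ a_{z,\bar\rho},\ a_{z,\bar\rho/2},\ \dots,\ a_{z,\rho}.
\end{equation}
It has $O(\log W(z,\rho))$ links. By Lemma \ref{compare}, the first link has $Q\le3/2$, and each link that changes the scale has $Q\le1+11N$. In particular $Q_{0,\bar\rho}\le\frac32\bar\rho^{\,CN}$.

If $\bar\rho<L$, this gives $|Bz|_{a_{0,\bar\rho}}\le\bar\rho/2$, so Lemma \ref{compare} also applies to the link from $a_{0,\bar\rho}$ to $a_{z,\bar\rho}$. If $\bar\rho=L$, then $W(z,\rho)\gtrsim L^{1/2}$ and this link has $Q\le M\le L^{\sigma/4}$. For small $N_0$ we obtain
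\begin{equation}\label{Q}
Q_{z,\rho}\lesssim W(z,\rho)^\sigma .
\end{equation}
From \eqref{class} and Lemma \ref{compare} it follows that
\begin{equation}\label{step}
\eta_{z,\rho}+|q_{z,\rho}-q_{z,\rho/2}|\lesssim N\jp a^{-\lambda}\min\{1,(\rho/\theta)^\gamma\}\,W(z,\rho)^{3\sigma}.
\end{equation}
If $L<\infty$, the ascending part of the chain gives $\jp a\lesssim ML^{\sigma/2}$. Since $\theta\le2L$ and $\eps\le N$, we get
\begin{equation}\label{top}
\jp a\lesssim L^\sigma,\qquad M\lesssim nL^{\gamma+\sigma}.
\end{equation}

\textbf{Step 2: proof of 1).} Write $W=W(z,|\alpha|)$. Suppose that $\alpha\ne0$ fits some $(z,\rho)$, and take the least such $\rho$. By minimality and Lemma \ref{compare},
$$\rho/3\le|B\alpha|_{a_{z,\rho}}\le\rho .$$
Hence $D(z,\alpha)\ge\rho/4$ by \eqref{fit}. The ratio $\rho/|\alpha|$ lies between $Q_{z,\rho}^{-1}$ and $3Q_{z,\rho}$. By \eqref{Q},
\begin{equation}\label{rho}
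W(z,\rho)\lesssim W^2,\qquad |\alpha|W^{-2\sigma}\lesssim\rho\lesssim|\alpha|W^{2\sigma},
\end{equation}
which proves 1) in this case. If $\alpha$ fits no $(z,\rho)$, then $L<\infty$ and $|\alpha|>L/M\ge L^{1-\sigma}$. In this case \eqref{top} gives $D\ge|B\alpha|\ge|\alpha|/\jp a\gtrsim|\alpha|^{1-2\sigma}$.

\textbf{Step 3: proof of 2).} Take $q=q_{0,1}$. For $\rho\ge1$, summing \eqref{step} gives $\eta_{0,\rho}+|q_{0,\rho}-q|\lesssim n\rho^{\gamma+3\sigma}$. If $z$ fits $(0,\rho)$ for some $\rho\ge1$, the least such $\rho$ is $\lesssim\jp z^{1+2\sigma}$, and 2) follows from \eqref{fit}. Otherwise $L<\infty$ and $|z|\ge L^{1-\sigma}$. By \eqref{S}, $|\delta_\alpha g|\lesssim\ell_0+M|\alpha|$ for all $\alpha$. Since $|q|\lesssim1$, \eqref{top} yields
$$|F(z)-q\cdot z|\lesssim L+M|z|\lesssim n|z|^{1+2\sigma+2\gamma}.$$

\textbf{Step 4: proof of 3).} As $\rho\to0$ we have $\eta_{z,\rho}\to0$, and the gradient of $g$ is a slope with error tending to zero. So $q_{z,\rho}\to\nabla F(z)$ by Lemma \ref{compare}. Summing \eqref{step},
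\begin{equation}\label{grad}
\eta_{z,\rho}+|\nabla F(z)-q_{z,\rho}|\lesssim m\rho^\gamma W(z,\rho)^{3\sigma}\qquad(\rho\le1).
\end{equation}
Next we estimate $q_{z,1}$ along \eqref{chain}, where now $\bar\rho\lesssim\jp z^2$. The first link contributes $O(m)$. The other links to which Lemma \ref{compare} applies contribute $O(m\jp z^{2\gamma+6\sigma})$ in total. If $\bar\rho=L$, the remaining link contributes $O(M)$, which is $O(m\jp z^{3\gamma})$ by \eqref{top}. This proves the gradient bound.

Finally let $|\alpha|\le1$. If $\alpha$ fits some $(z,\rho)$ with $\rho\le1$, then \eqref{fit}, \eqref{rho} and \eqref{grad} give $|R_\alpha F(z)|\lesssim m|\alpha|^{1+\gamma}W^{10\sigma}$. This suffices because $10\sigma\le\gamma/2$. Otherwise $|\alpha|\gtrsim\jp z^{-\sigma}$, and the claim follows from the gradient bound.
\end{proof}

\begin{lemma}\label{tangent}
Let $g\in C^1\cap\F_0(N,t)$, with $N$ small and $0<2t\le\ell_0$. Then $p=\nabla g(x)$ is a $CN$-slope of $g$ at $(x,t/\jp p)$.
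\end{lemma}

\begin{proof}
Put $\ell=t/\jp p$. For $j\ge0$ let $a_j$ be a slope at $(x,2^{1-j}\ell)$ satisfying \eqref{class}, with error $\eta_j$. The numbers $\tau_j=2^{1-j}\ell\jp{a_j}/t$ satisfy $\tau_{j+1}\le\frac34\tau_j$. Hence $\sum\eta_j\lesssim N\log(2+\tau_0)$. Since $a_j\to p$, we get
$$\tau_0\le2Q(a_0,p)\le2(2+\tau_0)^{CN}.$$
So $\tau_0\lesssim1$ and $\sum\eta_j\lesssim N$, whence $|(p-a_0)\cdot\alpha|\lesssim N|\alpha|_{a_0}$. In particular $|\alpha|_p\le\ell$ implies $|\alpha|_{a_0}\le2\ell$, and the claim follows.
\end{proof}

\section{Regularity of the nonlinear parabolic equation}

We need the subcritical theory for data that do not decay, so we include a proof. Fix $0<\beta<1/2$; constants in this section may depend on $\beta$. Let $\mathfrak S$ be the Banach algebra of continuous real functions $\mm(x,\alpha)$, $\alpha\neq0$, normed by the least $K$ such that $|\mm|\le K$ and
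\begin{align*}
|\mm(x+h,\alpha)-\mm(x,\alpha)|&\le K\min\{|h|^{\beta/2},|h||\alpha|^{\beta/2-1}\},\\
|\mm(x,\alpha)-\mm(x,-\alpha)|&\le K\min\{|\alpha|^{\beta/2},|\alpha|^{-1}\}.
\end{align*}
Define
$$T_\mm w(x)=c_d\int R_\alpha w(x)\,\mm(x,\alpha)\frac{d\alpha}{|\alpha|^{d+1}},\qquad \mm_f=\Big(1+\frac{(\delta_\alpha f)^2}{|\alpha|^2}\Big)^{-\frac{d+1}2}.$$
Then $\N(f)=T_{\mm_f}f$ and $T_1=-\Lambda$. The map $f\mapsto(\delta_\alpha f)^2/|\alpha|^2$ is a bounded quadratic map from $C^{1,\beta/2}$ to $\mathfrak S$. By the mean value theorem, $f\mapsto\mm_f$ is therefore smooth between these spaces, with derivatives bounded on bounded sets.

\begin{lemma}\label{op}
We have $\|T_\mm w\|_{L^\infty}\lesssim\|\mm\|\|w\|_{C^{1,\beta/2}}$ and $\|T_\mm w\|_{C^\beta}\lesssim\|\mm\|\|w\|_{C^{1,\beta}}$.
\end{lemma}

\begin{proof}
By symmetrization, $|\int_{|\alpha|>r}\alpha\,\mm\,|\alpha|^{-d-1}d\alpha|\lesssim\|\mm\|$ for all $r>0$. The first bound follows by splitting at $|\alpha|=1$. For the second, normalize both norms to one. Since $|R_\alpha w|\lesssim|\alpha|^{1+\beta}$,
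\begin{equation}\label{comm}
\int\|R_\alpha w\|_{L^\infty}|\mm(x+h,\alpha)-\mm(x,\alpha)|\frac{d\alpha}{|\alpha|^{d+1}}\lesssim|h|^{3\beta/2}.
\end{equation}
It remains to bound $T_\mm\delta_hw$. The region $|\alpha|\le|h|$ contributes $O(|h|^\beta)$. So does the region $|\alpha|>|h|$, by $|\delta_\alpha\delta_hw|\lesssim|h||\alpha|^\beta$, $|\nabla\delta_hw|\lesssim|h|^\beta$ and the first sentence of the proof.
\end{proof}

For $T\le1$, let $\mathbb F_T$ be the space of bounded uniformly continuous functions on $[0,T]\times\R^d$ that are bounded in $C^\beta$, with norm $\sup_t\|\cdot\|_{C^\beta}$. Let $\mathbb E_T$ be the space of $w$ with $w,\nabla w,\partial_tw\in\mathbb F_T$.

\begin{lemma}\label{schauder}
Let $\mm\in C([0,T];\mathfrak S)$ with $\inf\mm>0$. For $w_0\in C^{1,\beta}$ and $G\in\mathbb F_T$, the problem $\partial_tw=T_\mm w+G$, $w(0)=w_0$, has a unique solution in $\mathbb E_T$. It satisfies
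$$\|w(t)\|_{L^\infty}\le\|w_0\|_{L^\infty}+\int_0^t\|G\|_{L^\infty},\qquad \|w\|_{\mathbb E_T}\le C(\|w_0\|_{C^{1,\beta}}+\|G\|_{\mathbb F_T}),$$
where $C$ depends only on $d,\beta,\inf\mm$ and $\sup_t\|\mm\|$.
\end{lemma}

\begin{proof}
Along a maximizing sequence of $w(t)$ we have $\nabla w\to0$ and $\limsup T_\mm w\le0$. This gives the first estimate.

For the second we use a frequency localized maximum principle, as in \cite{WZ}. Let $w_j$, $j\ge1$, be the Littlewood--Paley piece of $w$ with spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. By \eqref{comm},
$$\|\partial_tw_j-T_\mm w_j\|_{L^\infty}\le C2^{-j\beta}\|G\|_{C^\beta}+C2^{-3j\beta/2}\|w\|_{C^{1,\beta}}.$$
Choose a Schwartz function $\varphi\ge0$ with integral one and spectrum in $\{|\xi|<1/2\}$. Put $\varphi_j=2^{jd}\varphi(2^j\cdot)$, so that $\varphi_j\lesssim2^{-j}|\alpha|^{-d-1}$ and $w_j*\varphi_j=0$. At a maximum point of $w_j$ we have $\nabla w_j=0$ and $\delta_\alpha w_j\le0$. Hence
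$$T_\mm w_j\le c2^j\int\delta_\alpha w_j\,\varphi_j(\alpha)\,d\alpha=-c2^j\sup w_j .$$
The same holds up to $o(1)$ along a maximizing sequence, and also for $-w_j$. Integrating in time,
$$2^{j(1+\beta)}\|w_j(t)\|_{L^\infty}\le C\big(\|w_0\|_{C^{1,\beta}}+\|G\|_{\mathbb F_T}+2^{-j\beta/2}\sup_t\|w\|_{C^{1,\beta}}\big).$$
We absorb the last term for large $j$, and use the $L^\infty$ bound for the other frequencies. Lemma \ref{op} then bounds $\partial_tw$.

For $\mm=1$ the Poisson formula gives a solution. The general case follows by the method of continuity along $1-s+s\mm$.
\end{proof}

\begin{proposition}\label{smooth}
For $f_0\in C^{1,\beta}$ there is $T>0$, depending only on $d,\beta$ and an upper bound for $\|f_0\|_{C^{1,\beta}}$, such that \eqref{eq} has a unique solution $f\in\mathbb E_T$ with $f(0)=f_0$. It satisfies $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ and
$$t^{j+k}\|\partial_t^j\nabla^kf(t)\|_{L^\infty}\le C(j,k,\|f_0\|_{C^{1,\beta}}).$$
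\end{proposition}

\begin{proof}
If $v\in\mathbb E_T$ and $v(0)=0$, interpolation gives $\|v(t)\|_{C^{1,\beta/2}}\lesssim T^{\beta/2}\|v\|_{\mathbb E_T}$. For $(s,h)$ near $(1,0)\in\R\times\R^d$, map $f$ to the solution of
$$\partial_tw=T_{\mm_{f_0}}w+(sT_{\mm_f}-T_{\mm_{f_0}})f+h\cdot\nabla f,\qquad w(0)=f_0 .$$
By Lemmas \ref{op} and \ref{schauder}, this is a contraction on $\{f(0)=f_0,\ \|f\|_{\mathbb E_T}\le K\}$, for any large $K$, once $T$ and $|(s,h)-(1,0)|$ are small. Taking $(s,h)=(1,0)$ gives existence and uniqueness. The $L^\infty$ bound follows from Lemma \ref{schauder}.

The fixed point depends smoothly on $(s,h)$, and by uniqueness it equals $f(st,x+th)$. Differentiating in $(s,h)$ gives the remaining bounds. This is Angenent's parameter argument \cite{An}.
\end{proof}

In particular, classical solutions are smooth after their initial time, and they can be continued as long as some $C^{1,\beta}$ norm stays bounded.

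\section{The main estimates}

\subsection{The nonlinear terms}

In a frame $(x,\ell,a)$ put $k(z,\alpha)=D(z,\alpha)^{-d-1}$ and $k_0(\alpha)=|\alpha|^{-d-1}$. For $g\in C^{1,\beta}$ define
$$\mathcal U(g)=c_d\int\frac{\alpha\,d\alpha}{(|\alpha|^2+(\delta_\alpha g)^2)^{\frac{d+1}2}},\qquad U(z)=c_d\int\alpha\,k(z,\alpha)\,d\alpha .$$
The field $\mathcal U(g)$ is bounded and continuous. A change of variables gives, at the point $x+\ell Bz$,
\begin{equation}\label{scaled}
\N(g)=\frac{c_d}{\jp a}\int R_\alpha F(z)\,k(z,\alpha)\,d\alpha,\qquad \mathcal U(g)=\frac{BU(z)}{\jp a}.
\end{equation}
The function $F$ is the sum of a bounded function and a linear one, so all these principal values exist.

\begin{lemma}\label{nonlinear}
In the setting of Lemma \ref{geom}, let $t>0$ and $g\in C^{1,\beta}$. Then $|U(z)-U(0)|\lesssim m$ for $|z|\le2$, and
$$c_d\int R_\alpha F(z)\,k(z,\alpha)\,d\alpha+U(0)\cdot\nabla F(z)=-\Lambda F(z)+\mathcal R(z)+\mathrm{const},$$
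where $|\mathcal R(z)|\lesssim m^2\jp z^{1/2}$.
\end{lemma}

\begin{proof}
Since $\int_{|\alpha|>1}\alpha k_0\,d\alpha=0$, the identity holds with
\begin{align*}
\frac{\mathcal R(z)}{c_d}={}&\int_{|\alpha|<1}R_\alpha F(z)\,(k(z,\alpha)-k_0)\,d\alpha+\nabla F(z)\c\int_{|\alpha|<1}\alpha\,k(0,\alpha)\,d\alpha\\
&+\int_{|\alpha|>1}\big[\delta_\alpha F(z)(k(z,\alpha)-k_0)-\delta_\alpha F(0)(k(0,\alpha)-k_0)\big]d\alpha\\
&-\nabla F(z)\cdot\int_{|\alpha|>1}\alpha\,(k(z,\alpha)-k(0,\alpha))\,d\alpha .
\end{align*}
By the triangle inequality,
\begin{gather*}
|D(z,\alpha)-|\alpha||\le|\delta_\alpha F(z)|,\qquad |D(z,\alpha)-D(0,\alpha)|\le|\delta_\alpha F(z)-\delta_\alpha F(0)|,\\
|D(z,\alpha)-D(z,-\alpha)|\le|R_\alpha F(z)+R_{-\alpha}F(z)|.
\end{gather*}
Recall that $2\sigma(d+2)=\gamma/4$. By Lemma \ref{geom} 1), the corresponding differences of $k$ obey the same bounds multiplied by $C|\alpha|^{-d-2}W(z,|\alpha|)^{\gamma/4}$.

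For $|\alpha|<1$, Lemma \ref{geom} 3) therefore gives
\begin{align*}
|R_\alpha F(z)|\,|k(z,\alpha)-k_0|&\lesssim m^2\jp z^{8\gamma}|\alpha|^{\gamma/4-d},\\
|\alpha|\,|k(z,\alpha)-k(z,-\alpha)|&\lesssim m\jp z^{5\gamma}|\alpha|^{\gamma/4-d}.
\end{align*}
These bound the first two terms of $\mathcal R$, after symmetrizing the second.

For $|\alpha|>1$ put $V=\jp z+|\alpha|$ and $\varrho=\min\{|z|,|\alpha|\}$. The gradient bound gives
$$|\delta_\alpha F(z)|+|\delta_\alpha F(0)|\lesssim m|\alpha|V^{3\gamma},\qquad |\delta_\alpha F(z)-\delta_\alpha F(0)|\lesssim m\varrho V^{3\gamma}.$$
Hence
$$|k(z,\alpha)-k_0|\lesssim mV^{4\gamma}|\alpha|^{-d-1},\qquad |k(z,\alpha)-k(0,\alpha)|\lesssim m\varrho V^{4\gamma}|\alpha|^{-d-2}.$$
The last two terms of $\mathcal R$ are thus bounded by
$$Cm^2\int_{|\alpha|>1}\frac{\varrho V^{7\gamma}}{|\alpha|^{d+1}}\,d\alpha\lesssim m^2\jp z^{8\gamma}=m^2\jp z^{1/2}.$$
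The same kernel bounds give the estimate for $U(z)-U(0)$.
\end{proof}

\subsection{Improvement of flatness}

\begin{proposition}\label{improve}
There are $C_*\ge6$ and $\eps_1>0$, depending only on $d$, with the following property. Let $0<\eps\le\eps_1$ and $N=C_*\eps$. Let $f$ be a classical solution on $[0,T]$ with $f(0)\in\F_\lambda(\eps,0)$. Suppose that, for every $t\le T$, the function $f(t)$ belongs to $\F_\lambda(N,t)$ and satisfies \eqref{S}. Then for all $t_0\in(0,T]$, $x_0\in\R^d$ and $\ell\le\ell_1$, the function $f(t_0)$ has a slope at $(x_0,\ell)$ that satisfies \eqref{class} with $N/2$ in place of $N$.
\end{proposition}

\begin{proof}
We shall choose a large constant $A\ge1$, then $C_*$, and then $\eps_1$. Let $a$ be a slope of $f(t_0)$ at $(x_0,\ell)$ satisfying \eqref{class}. Use the time $\theta=t/(\ell\jp a)$, let $\theta_0$ correspond to $t_0$, and put
$$n=N\jp a^{-\lambda}\min\{1,\theta_0^{-\gamma}\},\qquad \nu=n^{3/4},\qquad
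\theta_1=\begin{cases}0,&\theta_0<2A,\\ \theta_0-A,&\theta_0\ge2A.\end{cases}$$
Let $x(t)$ be any solution of
\begin{equation}\label{traj}
\dot x=\mathcal U(f(t))(x),\qquad x(t_0)=x_0,
\end{equation}
which exists on $[0,t_0]$ by Peano's theorem. Let $F(\theta,\cdot)$ represent $f(t)$ in the frame $(x(t),\ell,a)$. By \eqref{scaled},
\begin{equation}\label{Feq}
\partial_\theta F=c_d\int R_\alpha F\,k\,d\alpha+U(\theta,0)\cdot\nabla F+\text{a function of }\theta .
\end{equation}
We have $|F(\theta_0,\cdot)|\le n<\nu$ on the unit ball. Let $J\subset[\theta_1,\theta_0]$ be the largest interval containing $\theta_0$ on which $|F|\le\nu$ on the unit ball. Lemmas \ref{geom} and \ref{nonlinear} apply at each time in $J$.

\textbf{Step 1: Duhamel's formula.} For $\theta\in J$, the quantity $m$ in Lemma \ref{geom} is $\lesssim_A\nu(1+\theta^{-\gamma})$. Therefore
\begin{equation}\label{errors}
|\mathcal R(\theta,z)|\lesssim_A\nu^2(1+\theta^{-2\gamma})\jp z^{1/2},\qquad \int_J\sup_{|z|\le2}|U(\theta,z)-U(\theta,0)|\,d\theta\lesssim_A\nu .
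\end{equation}
Fix $\theta\in J$. By Lemma \ref{geom} 2), $F(\theta,z)=q\cdot z+G(z)$ with
\begin{equation}\label{G}
|G(z)|\lesssim N\jp a^{-\lambda}\min\{1,\theta^{-\gamma}\}\jp z^{3/2}\lesssim_An\jp z^{3/2}.
\end{equation}
Let $p_s$ be the Poisson kernel, and write
$$\tilde P_sG(z)=\int\big(p_s(z-y)-p_s(y)\big)G(y)\,dy,\qquad \tilde P_0G=G-G(0).$$
This operator reproduces linear functions. For $s\le2A$ and $|z|\le2$ we have
$$\int p_s(z-y)\jp y^{1/2}dy+\int|p_s(z-y)-p_s(y)|\jp y^{3/2}dy\lesssim_A1 .$$
Apply Duhamel's formula to the bounded function $F+b\cdot z$, and subtract the value at $z=0$. By \eqref{Feq} and \eqref{errors},
\begin{equation}\label{duhamel}
F(\theta_0,z)=q\cdot z+\tilde P_{\theta_0-\theta}G(z)+O_A(n^{3/2}),\qquad |z|\le2 .
\end{equation}

\textbf{Step 2: the frame remains valid.} The middle term in \eqref{duhamel} is $O_A(n)$. Since $|F(\theta_0,\cdot)|\le n$ on the unit ball, it follows that $|q|\lesssim_An$. Thus
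\begin{equation}\label{valid}
|F(\theta,z)|\lesssim_An\qquad(\theta\in J,\ |z|\le1).
\end{equation}
If $\eps_1$ is small, this bound is less than $\nu/2$. By continuity, $J=[\theta_1,\theta_0]$.

\textbf{Step 3: the gain.} We use \eqref{duhamel} with $\theta=\theta_1$.

If $\theta_0\ge2A$, then $\theta_1\ge\theta_0/2$. The first bound in \eqref{G} gives $|G|\lesssim n\jp z^{3/2}$, with a constant independent of $A$. For $|z|\le2$,
$$|\nabla^2\tilde P_AG(z)|\lesssim n\int\frac{A\jp y^{3/2}}{(A+|y|)^{d+3}}\,dy\lesssim A^{-1/2}n .$$

If $\theta_0<2A$, then $\theta_1=0$, and we apply Lemma \ref{geom} 2) with $\eps$ in place of $N$. This gives a decomposition with
$$|G|\lesssim\eps\jp a^{-\lambda}\jp z^{3/2}\lesssim_AC_*^{-1}n\jp z^{3/2}.$$

In both cases there is $q'$ such that
$$|F(\theta_0,z)-q'\cdot z|\le\big(CA^{-1/2}+C_AC_*^{-1}+C_An^{1/2}\big)n,\qquad |z|\le2 .$$
Choose $A$, $C_*$ and $\eps_1$, in this order, so that the right side is at most $n/10$. Then $|q'|\le2n$, and $a'=a+B^{-1}q'$ satisfies $Q(a,a')\le1+4n\le2$. Hence $a'$ is an $n/10$-slope at $(x_0,\ell)$. Finally,
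$$\frac n{10}\le\frac N2\jp{a'}^{-\lambda}\min\Big\{1,\Big(\frac{\ell\jp{a'}}{t_0}\Big)^\gamma\Big\}.\qedhere$$
\end{proof}

\subsection{The difference of two solutions}

\begin{lemma}\label{diff}
Let $f,g$ be classical solutions on $(0,T]$, where $T\le\ell_1$. Suppose that $f(t)$ and $g(t)$ belong to $\F_0(N,t)$ and satisfy \eqref{S} for all $t$. If $N$ is small, depending only on $d$, then
$$\|f(t)-g(t)\|_{L^\infty}\le(t/s)^{1/4}\|f(s)-g(s)\|_{L^\infty},\qquad 0<s\le t\le T .$$
\end{lemma}

\begin{proof}
Let $w=f-g$. The solutions are smooth with bounded derivatives for positive times. So it suffices to prove $\limsup\partial_tw(t,x_i)\le\|w(t)\|_{L^\infty}/(4t)$ along a maximizing sequence $x_i$ of $w(t)$, and to exchange $f$ and $g$.

Translate by $x_i$ and pass to a subsequence converging in $C^2_{\rm loc}$. The hypotheses pass to the limit, and so do the values of $\N$. We may thus assume that $w(t)$ attains its maximum at $0$. Then $\nabla f(t,0)=\nabla g(t,0)=:p$.

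Let $F,\tilde F$ represent $f(t),g(t)$ in the frame $(0,\ell,p)$ with $\ell=t/\jp p$. By Lemma \ref{tangent}, Lemma \ref{geom} applies to both with $\theta=1$ and $m\lesssim N$. Hence
$$|F(\alpha)|+|\tilde F(\alpha)|\lesssim N|\alpha|\jp\alpha^{3\gamma},\qquad -\frac{2\|w\|_{L^\infty}}\ell\le F-\tilde F\le0 .$$
Since $\nabla F(0)=\nabla\tilde F(0)=0$, \eqref{scaled} gives
$$\partial_tw(t,0)=\frac{c_d}{\jp p}\int\big[H(\alpha,F(\alpha))-H(\alpha,\tilde F(\alpha))\big]d\alpha,$$
where
$$H(\alpha,y)=\frac y{(|B\alpha|^2+(b\cdot\alpha+y)^2)^{\frac{d+1}2}}.$$
The function $H(\alpha,\cdot)$ is increasing for $|y|\le|\alpha|/(d+3)$. So the integrand is nonpositive for $|\alpha|\le K$, where $K=K(N)\to\infty$ as $N\to0$. For $|\alpha|>K$, Lemma \ref{geom} 1) bounds it by
$$|F-\tilde F|\,k+|\tilde F|\,|k-\tilde k|\lesssim|F-\tilde F|\,|\alpha|^{4\gamma-d-1}.$$
Therefore $\partial_tw(t,0)\le CK^{-3/4}\|w\|_{L^\infty}/(\ell\jp p)$. Since $\ell\jp p=t$, this proves the claim for small $N$.
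\end{proof}

We decrease $\eps_1$ so that all the preceding lemmas apply with $N=C_*\eps_1$.

\section{Proof of the main theorems}

We first treat smooth data, with bounds that do not depend on their smoothness.

\begin{proposition}\label{apriori}
Let $f_0\in C^2\cap\F_\lambda(\eps,0)$ with $0<\eps\le\eps_1$. If $\ell_0<\infty$, choose $M\ge2$ such that $|\delta_\alpha f_0|\le\ell_0/16$ for $|\alpha|\le\ell_0/M$. Then the classical solution exists on $[0,T_0)$, where $T_0=\infty$ if $\ell_0=\infty$, and $0<T_0\le\min\{1,\ell_1/3\}$ otherwise. On this interval $f(t)\in\F_\lambda(C_*\eps,t)$, condition \eqref{S} holds, and
\begin{equation}\label{euclid}
\|f(t)\|_{C^{1,\gamma/2}}\le C(1+t^{-\gamma}),\qquad \|f(t)-f_0\|_{L^\infty}\le C(t+t^{1-\gamma}).
\end{equation}
Here $C$ and $T_0$ depend only on $d,\eps,\ell_0,M$ and an upper bound for $\|f_0\|_{L^\infty}$.
\end{proposition}

\begin{proof}
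Put $N=C_*\eps$. We run a continuity argument on the hypotheses
\begin{equation}\label{boot}
f(t)\in\F_\lambda(N,t),\qquad \|f(t)-f_0\|_{L^\infty}\le\ell_0/32 .
\end{equation}
For $t\le\ell_0$, the second one implies \eqref{S}.

\textbf{Step 1: \eqref{boot} holds for a short time.} By Proposition \ref{smooth}, $f$ is bounded in $C^{1,\gamma}$ near $t=0$. So $\nabla f(t,x)$ is a $K\ell^\gamma$-slope at $(x,\ell)$, where $K$ depends on $f_0$. This implies \eqref{class} for $\ell\le\ell_*$, if $\ell_*$ and $t$ are small. For $\ell\ge\ell_*$ we use the slopes of $f_0$. They are bounded by Lemma \ref{compare} 2), and their errors increase by at most $2\|f(t)-f_0\|_{L^\infty}/\ell_*$.

\textbf{Step 2: \eqref{boot} implies \eqref{euclid}.} Use the scale $\ell=\ell_1$ if $\ell_0<\infty$, and $\ell=1+8\|f_0\|_{L^\infty}$ otherwise. The slopes at this scale are bounded, by \eqref{top} in the first case and by Lemma \ref{compare} 2) in the second. Lemma \ref{geom} 3) at $z=0$ gives, for $|\alpha|$ less than a fixed constant,
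$$|\nabla f(t,x)|+|\alpha|^{-1-\gamma/2}|R_\alpha f(t,x)|\le C(1+t^{-\gamma}).$$
The first bound in \eqref{euclid} follows, because
$$\alpha\cdot\delta_h\nabla f(x)=R_{h+\alpha}f(x)-R_hf(x)-R_\alpha f(x+h).$$
Next, the kernel in \eqref{eq} is at most $|\alpha|^{-d-1}$, and differs from it by $O(\|f\|_{L^\infty}|\alpha|^{-d-2})$. Splitting at $|\alpha|=1$ gives
$$\|\N(f)\|_{L^\infty}\lesssim(1+\|f\|_{L^\infty})\|f\|_{C^{1,\gamma/2}},$$
and the second bound follows by integration in time. In particular, the solution extends past any finite time up to which \eqref{boot} holds.

\textbf{Step 3: improvement.} Suppose that \eqref{boot} holds on $[0,T]$, with $0<T<T_0$. Proposition \ref{improve} replaces $N$ by $N/2$ at all scales $\ell\le\ell_1$.

If $\ell_0<\infty$, the $\eps$-slopes of $f_0$ at scales in $[\ell_1,\ell_0]$ satisfy $\jp a\le M_1:=CM(\ell_0/\ell_1)^\sigma$, by Lemma \ref{compare}. Using \eqref{euclid}, choose $T_0$ so small that
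$$\|f(t)-f_0\|_{L^\infty}\le\min\{\ell_0/64,\ \eps\ell_1/M_1\}.$$
The slopes of $f_0$ given by \eqref{class} at these scales are then $3\eps\jp a^{-\lambda}$-slopes of $f(t)$. Since $t\le\ell_1$ and $C_*\ge6$, we conclude in all cases that $f(T)\in\F_\lambda(N/2,T)$.

Near time $T$ the solution is bounded in $C^2$, so its gradient is a $K\ell$-slope at every scale $\ell$. Use the gradient at small scales and the slopes of $f(T)$ at the others, as in Step 1. This extends \eqref{boot} beyond $T$. Since \eqref{boot} is a closed condition, it holds on all of $[0,T_0)$.
\end{proof}

Let $f,g$ be two solutions as in Proposition \ref{apriori}, and let $T<T_0$. By \eqref{euclid} and Lemma \ref{diff}, for $0<s\le\min\{1,T\}$,
\begin{equation}\label{holder}
\sup_{0\le t\le T}\|f(t)-g(t)\|_{L^\infty}\le(T/s)^{1/4}\big(\|f_0-g_0\|_{L^\infty}+Cs^{15/16}\big).
\end{equation}
Taking $s=\|f_0-g_0\|_{L^\infty}$ when this is admissible, and using the $L^\infty$ bound otherwise, we obtain \eqref{stab} for these solutions.

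\begin{proof}[Proof of Theorems \ref{local} and \ref{global}]
Let $C_1$ be the constant in Lemma \ref{approx}, and set $C_0=C_*C_1$ and $\eps_0=\eps_1/C_0$. That lemma gives smooth $C_1\eps$-flat data converging uniformly to $f_0$. Proposition \ref{apriori} applies to them with $\lambda=0$ and a common value of $M$.

By \eqref{stab}, the solutions converge uniformly on $[0,T]\times\R^d$ for each $T<T_0$. By \eqref{euclid} and Proposition \ref{smooth}, all their derivatives are uniformly bounded away from $t=0$. The limit is therefore a classical solution with properties 1) and 2), and it inherits \eqref{stab}.

Let $\ell_0=\infty$, let $t$ be large, and put $\ell=\sqrt t$. Zero is an $O(t^{-1/2})$-slope of $f(t)$ at scale $\ell$, with a constant depending on $\|f_0\|_{L^\infty}$. By Lemma \ref{compare}, the slopes given by \eqref{class} at this scale are bounded, and then they are $O(t^{-\gamma/2})$. Lemma \ref{geom} 3) at $z=0$ now gives $\|\nabla f(t)\|_{L^\infty}=O(t^{-\gamma/2})$.
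\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
It remains to prove uniqueness. We may take the same finite scale $\ell_0$ for both solutions. Let $t_j\to0$ be times at which $f$ is $\eps_1$-flat, recalling that $\eps_1=C_0\eps_0$. The functions $f(t_j)$ are smooth and converge uniformly, so Proposition \ref{apriori} applies to them with common constants.

By the uniqueness in Proposition \ref{smooth}, $f(t)\in\F_0(C_*\eps_1,t-t_j)$ for $t_j\le t<\min\{T,T_0\}$. Letting $j\to\infty$, we find that $f(t)\in\F_0(C_*\eps_1,t)$, and that $f$ satisfies \eqref{S} and \eqref{euclid}. The same is true of $g$. Hence \eqref{holder} holds on a short interval, and letting $s\to0$ gives $f=g$ there. Proposition \ref{smooth} extends the equality to $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Parts 1) and 2) follow from Lemma \ref{zyg} 1).

Let $d=1$, and put $\eps=C[f_0]_r$, with $r=\infty$ in case 1). If $\eps=0$, then $f_0$ is constant, so assume $\eps>0$. Mollification increases neither $[f_0]_r$ nor $\|f_0'\|_{BMO}$. By Lemma \ref{zyg} 2), Proposition \ref{apriori} applies to the mollified data with $\lambda=1$ and $\ell_0=r$. By \eqref{stab}, it suffices to prove uniform bounds for these smooth solutions. The Besov bounds follow from Lemma \ref{zyg} 3), together with the $L^\infty$ bound in case 2).

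For the $BMO$ bound, fix $t_0\in(0,T_0)$ and put $N=C_*\eps\lesssim\|f_0'\|_{BMO}$. Let $x\in\R$. When the scale $\ell$ doubles, the quantity $\ell\jp a$ associated with \eqref{class} is multiplied by a factor in $[4/3,3]$. So there is a frame $(x,\ell,a)$ for $f(t_0)$ with $\theta_0\in[1/3,1]$, and $\ell\le3t_0\le\ell_1$. Put
$$J_x=\Big[x,\ x+\frac\ell{2\jp a}\Big],\qquad\text{so that}\quad |J_x|\sim t_0\jp a^{-2}.$$
In this frame $n\sim N/\jp a$ and $\partial_xf=a+\jp aF'$. Lemma \ref{geom} 3), with $\nu=n$, gives
\begin{equation}\label{b1}
|\partial_xf(t_0,y)-a|\lesssim N\qquad(y\in J_x).
\end{equation}

Follow both endpoints of $J_x$ back to time zero by \eqref{traj}. In the moving frame of Proposition \ref{improve}, the right endpoint starts at $z=1/2$ and has velocity $U(\theta,z)-U(\theta,0)$. By \eqref{errors} it stays in $[1/4,3/4]$, if $\eps_*$ is small. Thus at time zero the two trajectories bound, in the same order, an interval $\tilde J_x$. Using \eqref{valid} at $\theta=0$,
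\begin{equation}\label{b2}
|\tilde J_x|\sim|J_x|,\qquad \Big|\frac1{|\tilde J_x|}\int_{\tilde J_x}f_0'-a\Big|\lesssim N .
\end{equation}

Given an interval $I$, start at its left endpoint and cover it by consecutive intervals $J_{x_1},\dots,J_{x_K}$, stopping as soon as $I$ is covered. Finitely many suffice because $f(t_0)$ is Lipschitz. If $K=1$, the oscillation of $\partial_xf(t_0)$ on $I$ is $O(N)$ by \eqref{b1}.

Suppose $K\ge2$. By \eqref{b1}, adjacent intervals have comparable lengths, so $\sum|J_{x_i}|\sim|I|$. Use the same trajectory for the common endpoint of two adjacent intervals. Then the $\tilde J_{x_i}$ are consecutive, and their union is an interval $\tilde I$ with $|\tilde I|\sim|I|$. Let $c$ be the mean of $f_0'$ on $\tilde I$. By \eqref{b1} and \eqref{b2},
$$\int_I|\partial_xf(t_0)-c|\lesssim N|I|+\sum_i\int_{\tilde J_{x_i}}|f_0'-c|\lesssim\|f_0'\|_{BMO}|I| .\qedhere$$
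\end{proof}

\section{Appendix}

Since the ellipsoids vary from point to point, we approximate flat functions by a partition of unity adapted to a slowly varying metric, as in \cite[Section 1.4]{Ho}.

\begin{lemma}\label{approx}
Let $g$ be bounded, uniformly continuous and $\eps$-flat up to scale $\ell_0$, with $\eps$ small. For $0<\delta<\ell_0$ there is a smooth $g_\delta$, with bounded derivatives, that is $C_1\eps$-flat up to scale $\ell_0$ and satisfies $\|g_\delta-g\|_{L^\infty}\le\eps\delta$. Here $C_1\ge1$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $a_x$ be an $\eps$-slope at $(x,\delta)$, and let $E_x(r)=\{y:|y-x|_{a_x}\le r\}$. By Lemma \ref{compare}, the $a_x$ are bounded, and $Q(a_x,a_y)\le1+11\eps$ for $y\in E_x(\delta/2)$.

Choose a maximal disjoint family $E_{x_i}(\delta/32)$. The sets $E_{x_i}(\delta/8)$ cover $\R^d$, and by comparison of volumes the sets $E_{x_i}(\delta/4)$ have bounded overlap. Take a smooth partition of unity $\phi_i$ subordinate to the latter, with uniformly bounded derivatives and $|\alpha\cdot\nabla\phi_i|\lesssim|\alpha|_{a_{x_i}}/\delta$. Put
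$$A_i(y)=g(x_i)+a_{x_i}\cdot(y-x_i),\qquad g_\delta=\sum\phi_iA_i .$$
Then $|g_\delta-g|\le\eps\delta$. Moreover,
$$\nabla g_\delta(y)-a_y=\sum\phi_i(y)(a_{x_i}-a_y)+\sum\nabla\phi_i(y)\,(A_i(y)-g(y)),$$
so $|(\nabla g_\delta(y)-a_y)\cdot\alpha|\lesssim\eps|\alpha|_{a_y}$. Integrating along segments shows that $a_x$ is a $C\eps$-slope of $g_\delta$ at $(x,\ell)$ for $\ell\le\delta/2$. For $\ell\ge\delta/2$, every $\eps$-slope of $g$ is a $5\eps$-slope of $g_\delta$.
\end{proof}

\begin{lemma}\label{zyg}
Let $g$ be bounded and continuous.

\textbf{1)} If $[g]_{\ell_0}\le\eps$, then $g$ is uniformly continuous and $g\in\F_0(C\eps,0)$.

\textbf{2)} If in addition $d=1$, then $g\in\F_1(C\eps,0)$.

\textbf{3)} Let $d=1$, and let $g\in\F_1(N,t)$ satisfy \eqref{S}, with $N\le1/32$. Then $[g]_{\ell_0/M}\lesssim N$.
\end{lemma}

\begin{proof}
Let $\psi$ be an even mollifier supported in the unit ball, and put $g_r=g*\psi_r$ for $r\le\ell_0$. Since $\psi$ is even, and $\nabla^2\psi$ is even with mean zero, we have $|g-g_r|\lesssim\eps r$ and $|\nabla^2g_r|\lesssim\eps/r$. So $g$ is uniformly continuous, and $a(r)=\nabla g_r(x)$ satisfies
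$$|\delta_\alpha g(x)-a(r)\cdot\alpha|\lesssim\eps r\qquad(|\alpha|\le r).$$
Taking $r=\ell$ proves 1), because $|\alpha|\le|\alpha|_a$.

For 2), the function $r\jp{a(r)}$ is continuous, is at least $r$, and tends to zero with $r$. Choose $r\le\ell$ with $r\jp{a(r)}=\ell$.

For 3), consider slopes $a$ satisfying \eqref{class} at $x$ and at dyadic scales $\ell$. The radii $r=\ell/\jp a$ at consecutive scales have ratios in $[4/3,3]$. If $\ell_0<\infty$, the radius at scale $\ell_0$ is at least $\ell_0/M$. So for $|h|\le\ell_0/M$ one of these radii satisfies $|h|\le r\le3|h|$. Then \eqref{slope} gives
$$|g(x+h)+g(x-h)-2g(x)|\le2Nr\le6N|h| .\qedhere$$
\end{proof}

\end{document}
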